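\documentclass[11pt]{article}

\title{The symplectic embedding problem for domains in $\mathbb{R}^4$\\ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Free}{{\mathbb F}}
\newcommand{\op}{\operatorname}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
Several four-dimensional symplectic embedding problems have been solved by computable sequences of capacities, such as the ECH capacities of toric domains. We show that no such solution exists for general domains. There is no algorithm which decides whether one simply connected rational polyhedron in $\R^4$ symplectically embeds into another. Consequently, no computable sequence of capacities detects all obstructions to such embeddings. The undecidability persists when both domains are changed by a small fixed amount, and it already occurs for pairs of diffeomorphic domains. The main geometric step is to show that a thick domain can always be pushed off the cocore of a thin symplectic two-handle. This allows a simply connected domain to retain the monodromy of a flat surface bundle. The proof uses only holomorphic spheres.
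\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

By a {\em polyhedron\/} we mean a compact four-dimensional piecewise linear submanifold of $\R^4$, given as a finite union of simplices with rational vertices. We say that a polyhedron $P$ {\em embeds\/} into a polyhedron $P'$ if there is a smooth embedding $\op{int}(P)\to\op{int}(P')$ preserving the standard symplectic form. Since Gromov's nonsqueezing theorem \cite{gromov}, a basic goal of symplectic geometry has been to determine when embeddings between domains exist; see the surveys \cite{chls,schlenk}.

In four dimensions there are complete answers for some large families of domains. McDuff \cite{mcd} proved that the ECH capacities of Hutchings \cite{qech}, which for an ellipsoid are given by a simple arithmetic rule, determine when one open ellipsoid embeds into another. Cristofaro-Gardiner \cite{cg} proved the same for embeddings of a concave toric domain into a convex one. For polydisks the ECH capacities are not sufficient, and stronger obstructions were found by Hind-Lisi \cite{hl} and Hutchings \cite{beyond}. The latter obstructions are again combinatorial.

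In \cite{alt}, Hutchings proposed the general aim of narrowing the distance between capacities that are defined geometrically and capacities that one can calculate. He showed that the known values of the ECH capacities of convex and concave toric domains can be recovered just from the least area of a holomorphic curve through a given number of points. It is then natural to ask whether, by refining such constructions, one could eventually reach an effective criterion for all four-dimensional embedding problems.

Some limits are already known. Following Markov's work \cite{markov} on the homeomorphism problem, Seidel \cite{seidel} and McLean \cite{mclean} proved that recognition problems for Liouville and Stein manifolds are undecidable in high dimensions. Leipold-Vallentin \cite{lv} showed that computing the Ekeland-Hofer-Zehnder capacity of a convex polytope is NP-hard when the dimension is part of the input, although Haim-Kislev \cite{hk} gives a finite formula for it. Joksimovi\'c-Ziltener \cite{jz} and Guggisberg-Ziltener \cite{gz} proved negative results about generating all capacities from a small set and about recognizing manifolds from their capacities. These results leave open whether an algorithm can decide the embedding problem for domains in $\R^4$.

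In this note we show that there is no such algorithm.

\begin{theorem}
\label{thm:main}
There is no algorithm which, given two simply connected polyhedra $P,P'\subset\R^4$, decides whether $P$ embeds into $P'$.
\end{theorem}

Call a sequence of real-valued functions $c_1,c_2,\ldots$ on the set of simply connected polyhedra {\em computable\/} if there is an algorithm which, given $P$, $k$ and $n$, outputs $c_k(P)$ with error less than $1/n$.

\begin{corollary}
\label{cor:capacities}
Let $c_1,c_2,\ldots$ be a computable sequence of functions which are monotone under embeddings. Then there are simply connected polyhedra $P,P'\subset\R^4$ such that $c_k(P)\le c_k(P')$ for every $k$, but $P$ does not embed into $P'$.
\end{corollary}

These statements do not rest on borderline cases. We associate a simply connected domain $X_w\subset\R^4$ to each word $w$ in a group with unsolvable word problem. Words of the same length give diffeomorphic domains of the same volume. If $w$ is trivial in the group, then $X_w$ is symplectomorphic to a standard member of the family. Otherwise $X_w$ does not embed into the standard member, even after the first is shrunk and the second is enlarged by a fixed distance. See Theorem~\ref{thm:properties}.

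To build $X_w$, we start with a flat bundle in $\R^4$ whose base and fiber are planar surfaces, and whose monodromy encodes $w$. The group theory here is due to Mihailova \cite{mihailova}. Its use in braid groups, including the device of moving a pair of mutually inverse factors, is adapted from the proof by Liberman-Teicher \cite{lt} that Hurwitz equivalence is undecidable. We then kill the fundamental group with thin symplectic two-handles. This erases the monodromy from the smooth topology, and the problem is to recover it from an arbitrary symplectic embedding.

We do this using holomorphic curves of small area at two different scales. The smaller curves replace the cocores of the handles, and they are too small to meet the thick part of the embedded domain. This is similar in spirit to the proof of the symplectic camel theorem \cite{mt}. After removing the cocores we use the principle behind the capacities in \cite{alt}: for every almost complex structure there is a curve of controlled area through any given point. Such a curve is forced to contain a copy of the fiber, and this identifies the monodromy.

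\section{Definition of the domains $X_w$}
\label{sec:definition}

We use coordinates $(z,\zeta)$ on $\C^2=\R^4$, with $z=x+iy$. Let $\sigma$ be the standard area form on $\C$ and let $\lambda_0=(x\,dy-y\,dx)/2$ be its usual primitive. Let $\omega$ and $\lambda$ be the sums of the pullbacks of these forms from the two factors of $\C^2$.

\subsection{The group}

Fix a finitely presented group $\Gamma_0$ with unsolvable word problem \cite{boone,novikov}. By \cite{hnn}, the free product $\Gamma_0*\Z$ is a subgroup of a finitely presented group with two generators,
\[
\Gamma=\langle a,b\mid r_1,\ldots,r_n\rangle .
\]
Let $\Free$ be the free group on $a,b$, and let $q:\Free\to\Gamma$ be the projection. Choose $s_1,\ldots,s_k\in\Free$ projecting to generators of $\Gamma_0$, and $t\in\Free$ projecting to a generator of $\Z$.

A {\em word\/} is a string $w=w_1\cdots w_\ell$, with $\ell\ge1$, in the letters $s_i^{\pm1}$ and a blank letter $e$ standing for $1\in\Free$. Write $\bar w\in\Free$ for the product of its letters. We call $w$ {\em trivial\/} if $q(\bar w)=1$. The trivial words are recursively enumerable. Since the word problem is unsolvable, the nontrivial words are not.

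Define
\[
G=\Free\times\Free,\qquad H=\{(g_1,g_2)\in G\mid q(g_1)=q(g_2)\}.
\]
The group $H$ is generated by $(a,a)$, $(b,b)$ and the elements $(r_j,1)$; denote these generators by $h_1,\ldots,h_m$. Let $H_w\subset G$ be the subgroup generated by $H$ and $(\bar wt\bar w^{-1},t)$.

\begin{lemma}
\label{lem:group}
If $gH_wg^{-1}\subset H$ for some $g\in G$, then $w$ is trivial.
\end{lemma}

\begin{proof}
Write $g=(g_1,g_2)$. Applying the hypothesis to $(\bar wt\bar w^{-1},t)$ and $(t,t)$ gives
\[
q(g_1\bar wt\bar w^{-1}g_1^{-1})=q(g_2tg_2^{-1})=q(g_1tg_1^{-1}).
\]
Thus $q(\bar w)\in\Gamma_0$ commutes with the generator of $\Z$ in $\Gamma_0*\Z$, so $q(\bar w)=1$.
\end{proof}

\subsection{The fiber}

Choose a compact connected smooth domain $F^-\subset\C$ with outer boundary circle $\partial_0F^-$ and inner boundary circles $\partial_1F^-,\ldots,\partial_6F^-$. We require that $\partial_iF^-$ enclose area $a_i=2^i$ for $1\le i\le6$, and that $\op{area}(F^-)<1/20$. Put $a_0=a_1+\cdots+a_6$. Let $D^-$ be the closed disk bounded by $\partial_0F^-$.

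Let $F^0\subset\op{int}(F^-)$ be obtained by deleting a collar of the boundary. Denote its boundary circles, all oriented counterclockwise, by $\gamma_0,\ldots,\gamma_6$. Then $\gamma_i$ encloses an area within $1/20$ of $a_i$. By interior estimates for holomorphic functions, we can fix $\beta$ with $0<\beta<\op{area}(F^-)$ such that every holomorphic function $f$ on $\op{int}(F^-)$ satisfies
\begin{equation}
\label{eqn:beta}
\int|f'|^2\sigma\le\beta\quad\Longrightarrow\quad\left|\int_{\gamma_i}f^*\lambda_0\right|<\frac1{20}\quad\mbox{for all $i$.}
\end{equation}
By adding collars, choose domains $F$ and $F^+$ with
\[
F^-\subset\op{int}(F),\qquad F\subset\op{int}(F^+),\qquad\op{area}(F^+)<\op{area}(F^-)+\beta.
\]
Cap off the boundary circles of $F^+$ with abstract disks, with centers $p_0,\ldots,p_6$, to obtain a sphere $S$ of area
\begin{equation}
\label{eqn:delta}
\delta=\op{area}(F^-)+\beta<2\op{area}(F^-)<1/10.
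\end{equation}
Thus the holes of $F^-$ have large area in $\C$ and small area in $S$.

Let $\op{PMod}$ denote the pure mapping class group of $(S;p_0,\ldots,p_6)$. The pure mapping class group of a sphere with four marked points is freely generated by the Dehn twists along two essential curves with geometric intersection number two \cite[\S4.2]{fm}. Take disjoint disks in $S$ containing respectively $p_1,p_2,p_3$ and $p_4,p_5,p_6$, and no other marked points. In each of these disks take such a pair of curves, lying in $\op{int}(F^-)$. Area-preserving Dehn twists along the four curves define an action of $G$ on $S$ which is supported in $\op{int}(F^-)$; the two factors commute because their supports are disjoint. Forgetting either $p_4,p_5,p_6$ or $p_1,p_2,p_3$ defines a homomorphism
\begin{equation}
\label{eqn:forget}
\op{PMod}\longrightarrow G
\end{equation}
which is a left inverse of the resulting map $G\to\op{PMod}$.

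Extending by the identity, we also let $G$ act on $\C$. Every compactly supported area-preserving diffeomorphism of an open disk is Hamiltonian. So each $g\in G$ is the time one map of an isotopy $\phi_x$, $x\in[0,1]$, generated by Hamiltonians $k_x$ which are supported in $\op{int}(D^-)$ and vanish for $x$ near $0$ and $1$. Our convention is that the generating vector field contracts with $\sigma$ to give $-dk_x$. Then
\begin{equation}
\label{eqn:suspension}
\Psi_g(x+iy,\zeta)=\bigl(x+i(y+k_x(\phi_x(\zeta))),\,\phi_x(\zeta)\bigr)
\end{equation}
is a symplectomorphism of the slab $\{0\le x\le1\}$. It equals the identity near $x=0$ and wherever $\zeta\notin D^-$, and it equals $\op{id}\times g$ near $x=1$. Fix such a map $\Psi_g$ for each of the finitely many elements $h_j$, $(t,t)^{\pm1}$, $(s_i,1)^{\pm1}$ and $1$. Let $k_{\max}$ be an upper bound for all of the functions $|k_x|$.

\subsection{The flat bundle}

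Fix $r_0>0$ such that the closed $r_0$-neighborhood $F_1$ of $F^-$ lies in $\op{int}(F)$. Fix an integer $n_0$ with $n_0\pi r_0^2>1$.

For each $\ell\ge1$ choose a compact connected smooth domain $\Sigma=\Sigma_\ell$ in the $z$-plane, as follows.
\begin{itemize}
\item The part with $-1\le x\le\ell+1$ is the rectangle $[-1,\ell+1]\times[-1,1]$.
\item The {\em left part\/} $\Sigma\cap\{x\le0\}$ is a disk with $m$ holes which does not depend on $\ell$. The {\em right part\/} $\Sigma\cap\{x\ge\ell\}$ is the translate by $\ell$ of a fixed disk with two holes.
\item Above each hole there is a {\em band\/} $[c,c+1]\times[d,d+1]\subset\Sigma$, whose lower edge is on the boundary of the hole and whose upper edge is on the outer boundary. The strips $\{c\le x\le c+1\}$ of the different bands are disjoint. Within such a strip, the rest of $\Sigma$ has distance more than $k_{\max}+1$ from the band.
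\item The interior of the left part contains a closed round disk $B$, disjoint from these strips, with area more than $100$ and radius more than $(2n_0+2)r_0$. Let $z_0$ denote its center.
\end{itemize}

To {\em insert\/} $g\in G$ in a rectangle of width one means to replace the product of this rectangle with $F$ by its image under the corresponding horizontal translate of $\Psi_g$.

\begin{definition}
Let $w$ be a word of length $\ell$. Define $N_w\subset\R^4$ by starting with $\Sigma\times F$ and making the following insertions. Insert $h_1,\ldots,h_m$ in the bands of the left part, and $(t,t)$ and $(t,t)^{-1}$ in the bands of the right part. For $j=1,\ldots,\ell$, insert $(w_j,1)^{-1}$ in the rectangle $[j-1,j]\times[-1,1]$.
\end{definition}

By \eqref{eqn:suspension}, $N_w$ is a flat $F$-bundle over $\Sigma$ with structure group $G$, and $\omega$ is the product form in the flat local trivializations. The holonomy group at $z_0$ is $H_w$. A loop which encloses exactly the two right holes, within the right part, has trivial holonomy.

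Let $\Sigma^-$ and $\Sigma^+$ be obtained from $\Sigma$ by deleting and adding a collar of small fixed width, with $B\subset\op{int}(\Sigma^-)$. The same construction applied to $\Sigma^\pm\times F^\pm$ gives domains $N_w^\pm$. Define
\[
K_w=N_w^-\cup(B\times F_1).
\]
Only finitely many different pieces are used. Hence there is $\kappa>0$, independent of $w$, such that the closed $2\kappa$-neighborhoods of $K_w$ and $N_w$ lie in $\op{int}(N_w)$ and $\op{int}(N_w^+)$ respectively.

\subsection{The handles}

Fix $\zeta_0\in\op{int}(F)\setminus D^-$. The {\em cores\/} are the following $m+8$ disjoint closed disks in $\R^4$. The six {\em vertical\/} cores are the products of $\{z_0\}$ with the closures of the holes of $F$. The $m+2$ {\em horizontal\/} cores are the products of the closures of the holes of $\Sigma$ with $\{\zeta_0\}$. Near $\{z=z_0\}$ and near $\{\zeta=\zeta_0\}$ the set $N_w$ agrees with $\Sigma\times F$, so each core meets $N_w$ exactly along its boundary.

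For each core $\Delta$, translate and possibly interchange the coordinates $z,\zeta$ to get coordinates $(u,v)$ with $\Delta\subset\{u=0\}$, whose origin is a point of $\Delta\setminus N_w^+$. Fix $r>0$ so that each bidisk $\{|u|\le r,\,|v|\le r\}$ is disjoint from $N_w^+$, from the other bidisks, and from the other cores. These choices can be made independently of $w$, up to translating the right part.

Our target will be built from the blank word $e^\ell$. Let $\Theta$ be the union of $N_{e^\ell}$ and the cores, and let $W_\epsilon$ be the open $\epsilon$-neighborhood of $\Theta$. For small $\eta\in(0,r)$ define the open set
\[
U=\op{int}(N^+_{e^\ell})\cup\bigcup_\Delta\{(u,v)\mid |u|<\eta,\;(0,v)\in\op{int}(\Delta)\}.
\]
The {\em cocores\/} are the disks $\{|u|<\eta,\,v=0\}$, which are properly embedded in $U$. Let $V\subset U$ be the complement of the cocores. The inclusion $N_{e^\ell}\subset V$ is a homotopy equivalence.

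\begin{lemma}
\label{lem:handle}
(proved in \S\ref{sec:handle})
For every sufficiently small $\eta$ there is $\epsilon>0$, independent of $\ell$, with the following property. Let $O\subset\R^4$ be open, let $K$ be a compact set whose closed $\kappa$-neighborhood lies in $O$, and let $\varphi:O\to W_\epsilon$ be a symplectic embedding. Then $W_\epsilon\subset U$, and there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $U$ with $\psi(\varphi(K))\subset V$.
\end{lemma}

\begin{lemma}
\label{lem:ruled}
(proved in \S\ref{sec:ruled})
For all sufficiently small $\eta$, independent of $\ell$, there exist:
\begin{itemize}
\item a closed surface $\widehat\Sigma$ with an area form, containing $\Sigma$ as a $\pi_1$-injective subsurface;
\item a flat $S$-bundle $M\to\widehat\Sigma$ with holonomy group $H$, equipped with the locally product symplectic form;
\item a symplectic embedding $\iota:V\to M\setminus(Z_0\cup\cdots\cup Z_6)$, where $Z_i$ is the section determined by $p_i$.
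\end{itemize}
The restriction of $\iota$ to $N_{e^\ell}$ is a map of flat bundles, given by the inclusions $\Sigma\subset\widehat\Sigma$ and $F\subset S$.
\end{lemma}

Fix $\eta$ and $\epsilon$ as in these lemmas. Then fix a small $s>0$, with $3s<\min(\epsilon,\kappa)$.

\begin{definition}
\label{def:X}
For a word $w$, define
\[
X_w=N_w\cup\bigcup_\Delta\{(u,v)\mid|u|\le2s,\;(0,v)\in\Delta\}.
\]
Let $X_w^{\inn}$ be the set of points at distance more than $s$ from $\R^4\setminus X_w$. Let $X_w^{\out}$ be the set of points at distance less than $s$ from $X_w$.
\end{definition}

For $s$ small, $X_w$ is a compact domain with corners, obtained by attaching two-handles to $N_w$. The open set $X_w^{\inn}$ contains the closed $\kappa$-neighborhood of $K_w$ and the disk $\{z_0\}\times D^-$. Also $X_{e^\ell}^{\out}\subset W_\epsilon$.

\section{Proof of the thin handle lemma}
\label{sec:handle}

We will repeatedly use the {\em monotonicity inequality\/}: a complex curve which is closed in an open Euclidean ball of radius $\rho$, and which passes through the center, has area at least $\pi\rho^2$.

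\begin{proof}[Proof of Lemma~\ref{lem:handle}.]
We take $\epsilon$ small enough that the closure of $W_{11\epsilon}$ lies in $U$, and that $W_\rho$ meets each bidisk exactly in $\{|u|<\rho\}$ for $\rho\le11\epsilon$. This is possible independently of $\ell$. The further smallness conditions below involve only $r$, $\eta$ and $\kappa$.

{\em Step 1: Closing up the cocores.}
Give the Riemann sphere $\widehat\C$ an area form which is standard on $\{|u|\le r\}$. For each core, glue a separate copy of $\widehat\C\times\{|v|<r\}$ to $U$ along $\{|u|<\eta,\,|v|<r\}$. We call these copies {\em sheets\/}. The result is a Hausdorff symplectic manifold $\widehat U$, to which the standard complex structure $J_0$ extends.

Choose a compatible almost complex structure $J_1$ on $\widehat U$ which equals $\varphi_*J_0$ on the image of the closed $\kappa$-neighborhood of $K$, and equals $J_0$ outside $W_\epsilon$. Join $J_0$ to $J_1$ by a smooth path of compatible structures $J_\tau$, all equal to $J_0$ outside $W_\epsilon$.

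Fix one sheet. Below, sets described in terms of $u$ and $v$ lie in this sheet, and $u=\infty$ is allowed. Call an embedded $J_\tau$-holomorphic sphere $C\subset\widehat U$ {\em admissible\/} if:
\begin{itemize}
\item $C$ is homologous to $\widehat\C\times\{0\}$ and contains $(\infty,0)$;
\item $C$ is disjoint from $T=\{|u|\ge3\epsilon,\,|v|=r/2\}$;
\item $C$ has intersection number one with the disk $\{u=\infty,\,|v|\le r/2\}$.
\end{itemize}

{\em Step 2: Estimates for admissible spheres.}
Let $C$ be admissible. The projection of $C\cap\{|u|\ge3\epsilon,\,|v|<r/2\}$ to $\{|u|\ge3\epsilon\}$ is proper and holomorphic of degree one. So this part of $C$ is the graph of a holomorphic function $v=h(u)$ with $h(\infty)=0$. Let $C^{\inn}$ be the complementary closed disk in $C$. Since $C$ has the same area as $\widehat\C$, we have
\begin{equation}
\label{eqn:area}
\op{area}(C^{\inn})+\int_{|u|\ge3\epsilon}|h'|^2\sigma=9\pi\epsilon^2.
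\end{equation}
Write $h(u)=\sum_{j\ge1}b_j(3\epsilon/u)^j$. The integral in \eqref{eqn:area} equals $\pi\sum_jj|b_j|^2$, so $|b_j|\le3\epsilon$ for every $j$. In particular,
\begin{equation}
\label{eqn:h}
|h(u)|\le3\epsilon\qquad\mbox{when $|u|\ge6\epsilon$.}
\end{equation}

Next we claim that
\begin{equation}
\label{eqn:confined}
C^{\inn}\subset W_{7\epsilon}.
\end{equation}
The boundary of $C^{\inn}$ has distance $3\epsilon$ from $\Theta$. If \eqref{eqn:confined} fails, then $C^{\inn}$ contains a point of $U$ at distance $7\epsilon$ from $\Theta$. The ball of radius $7\epsilon/2$ about this point lies in $U$, and it misses both $W_\epsilon$ and $\partial C^{\inn}$. The monotonicity inequality now contradicts \eqref{eqn:area}.

We now show that $C$ stays a definite distance away from $T$. By \eqref{eqn:h} and \eqref{eqn:confined}, every point of $C$ lying over the annulus $\Omega=\{3\epsilon<|v|<r\}$ has $|u|\le7\epsilon$. Define $\Phi:\Omega\to[0,\log7]$ by
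\[
\Phi(v)=\max\bigl(\{0\}\cup\{\log(|u|/\epsilon)\mid(u,v)\in C,\;|u|>\epsilon\}\bigr).
\]
This function is upper semicontinuous because $C$ is compact. It is also subharmonic. To see this, it is enough to check the mean value inequality on small circles about a point $v_0$ with $\Phi(v_0)>0$. The set $C\cap\{|u|>\epsilon,\,v\in\Omega\}$ is a complex curve. Since $|u|$ is bounded on it, none of its components lies in a line $v=\op{const}$. So near a point realizing $\Phi(v_0)$ it has a holomorphic parametrization $\xi\mapsto(u(\xi),v_0+\xi^j)$, and the mean value property of $\log|u(\xi)|$ gives the inequality.

By \eqref{eqn:area}, the set where $\Phi>0$ has area at most $9\pi\epsilon^2$. The mean value inequality on disks of radius $r/8$ therefore gives
\[
\Phi(v)\le576(\log7)\,\epsilon^2/r^2<\log2\qquad\mbox{when $r/4\le|v|\le3r/4$,}
\]
provided that $\epsilon$ is small. Thus
\begin{equation}
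\label{eqn:improved}
C\cap\{|u|\ge2\epsilon,\;r/4\le|v|\le3r/4\}=\emptyset.
\end{equation}

{\em Step 3: Existence of admissible spheres.}
Let $\mathcal M$ be the set of pairs $(\tau,C)$ where $C$ is an admissible $J_\tau$-holomorphic sphere. An embedded holomorphic sphere with trivial normal bundle is automatically regular, and the kernel of its normal Cauchy-Riemann operator is two-dimensional, with every nonzero element nowhere vanishing \cite{hls}. Such a sphere is therefore regular and isolated among spheres through a given point. The remaining conditions in the definition of admissibility are open. Hence $\mathcal M\to[0,1]$ is a local diffeomorphism.

We claim that $\mathcal M$ is compact. By \eqref{eqn:confined}, all admissible spheres lie in a fixed compact subset of $\widehat U$. So by Gromov compactness, a sequence in $\mathcal M$ has a subsequence converging to a stable curve of genus zero. By \eqref{eqn:improved}, the parts of the spheres in $\{|u|>2\epsilon,\,|v|<r/2\}$ are graphs of holomorphic functions bounded by $r/4$. In this region the limit is therefore a single graph with multiplicity one. One component of the limit contains this graph. Every other component lies in the closure of $W_{7\epsilon}$, where $\omega$ is exact, and so is constant. The limit is thus a somewhere injective sphere. It is embedded by the adjunction formula, and admissible by \eqref{eqn:improved}.

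It follows that there is a smooth path $C_\tau$ of admissible spheres with $C_0=\widehat\C\times\{0\}$. We obtain one such path for each sheet. For a given $\tau$, the spheres belonging to different sheets are distinct and have intersection number zero, so they are disjoint.

{\em Step 4: The isotopy.}
By \eqref{eqn:area}, the set $C_1\cap W_\epsilon$ has area at most $9\pi\epsilon^2$. If $C_1$ met $\varphi(K)$, then the monotonicity inequality in $O$ would show that this area is at least $\pi\kappa^2$. Taking $3\epsilon<\kappa$, we conclude that $C_1\cap\varphi(K)=\emptyset$.

Fix a cutoff function $\chi(u)$ which equals $1$ for $|u|\le\eta/3$ and $0$ for $|u|\ge\eta/2$. Let $E_\tau\subset U$ be the union of $C_\tau^{\inn}$ and the graph of $\chi h_\tau$ over $\{3\epsilon\le|u|<\eta\}$. Assume that $7\epsilon<\eta/3$. By \eqref{eqn:h} and the Cauchy estimates, $\chi h_\tau$ is $C^1$-small on $\{\eta/3\le|u|\le\eta/2\}$ when $\epsilon$ is small. So $E_\tau$ is a smooth family of properly embedded symplectic disks which is constant outside a compact set. The disks for different sheets are disjoint, $E_0$ is the cocore, and $E_1$ misses $\varphi(K)$.

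By Stokes's theorem these disks all have the same area. By Moser's argument we can parametrize them by symplectic embeddings $j_\tau:E_0\to U$ which equal the inclusion for $\tau=0$ and outside a compact set. The one-form $\omega(\partial_\tau j_\tau,dj_\tau(\cdot))$ on $E_0$ is closed and compactly supported, so it is the differential of a compactly supported function. Extend this to a compactly supported function on $U$ whose full differential along $E_\tau$ is $\omega(\partial_\tau j_\tau,\cdot)$. Doing this for all sheets at once, we obtain a compactly supported Hamiltonian isotopy of $U$ taking each $E_0$ to $E_\tau$. Let $\psi$ be the inverse of its time one map.
\end{proof}

\section{Embedding into a ruled surface}
\label{sec:ruled}

The fibers of $M$ have area less than $1/10$, while the vertical cores have much larger area. To make room for the punctured cores, we let them spread out in the direction of the base.

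\begin{proof}[Proof of Lemma~\ref{lem:ruled}.]
Fill in the holes of $\op{int}(\Sigma^+)$, and then delete the $m+2$ points lying under the horizontal cocores. The result is symplectomorphic to the interior of a compact planar surface with an area form. Let $\widehat\Sigma$ be the double of this compact surface. The double retracts onto one half. So $\pi_1(\Sigma)$ injects into $\pi_1(\widehat\Sigma)$, and the holonomy of $N_{e^\ell}$ extends to $\pi_1(\widehat\Sigma)$ with the same image $H$. This defines $M$, together with an inclusion $\op{int}(N^+_{e^\ell})\to M$. Since $G$ acts trivially near $\zeta_0$, this inclusion extends by the identity map over the horizontal handles with their cocores removed.

Now consider the $i^{th}$ vertical core. Identify its interior, with the point $v=0$ removed, with an annulus $(0,A)\times\R/\Z$ with area form $d\mu\wedge d\theta$. We can arrange that $\mu\to0$ at the puncture and that $\partial_iF^+=\{\mu=\mu_0\}$. Here $\mu_0<A<64$. Let $b$ be the area of the cap of $S$ containing $p_i$. On the cap and the adjacent collar we can take a Darboux coordinate $\xi$, centered at $p_i$, such that $\pi|\xi|^2=\mu-\mu_0+b$ and $\arg\xi=2\pi\theta$ on the collar.

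Choose a smooth function $\rho:[0,A]\to[0,\infty)$ which vanishes for $\mu\ge\mu_0-b/2$, such that
\[
p(\mu)=\mu-\mu_0+b+\pi\rho(\mu)^2
\]
lies in $(0,b)$ whenever $\mu<\mu_0$. In particular $\pi\rho^2<64$. Define a map $[0,A]\times\R/\Z\to B\times S\subset M$ by
\[
z=z_0+\rho(\mu)e^{-2\pi i\theta},\qquad\xi=\sqrt{p(\mu)/\pi}\,e^{2\pi i\theta}.
\]
The symplectic form pulls back to $d(p-\pi\rho^2)\wedge d\theta=d\mu\wedge d\theta$. The map is an embedding, since $\mu$ can be recovered from $\pi|\xi|^2-\pi|z-z_0|^2$ and $\theta$ from $\arg\xi$. It agrees with the given inclusion for $\mu\ge\mu_0$, and it sends $\{\mu<\mu_0\}$ into the product of $\op{int}(B)$ with the punctured open cap.

A trivialization of the normal bundle over one end of an annulus extends over the annulus. So by the relative symplectic neighborhood theorem, for small $\eta$ the map extends to a symplectic embedding of $\{|u|<\eta\}\times[0,A]\times\R/\Z$ which is the product embedding where $\mu\ge\mu_0-b/4$. For small $\eta$ the part with $\mu<\mu_0$ still maps into the product of $B$ with the punctured open cap. It therefore misses $N^+_{e^\ell}$, the sections $Z_j$, and the images of the other handles. This construction takes place over $B$, so it does not depend on $\ell$.
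\end{proof}

The areas of the holes of $F^-$ in $\C$ are not visible in $M$, but they can be recovered from the one-form $\lambda$ on $V$.

\begin{lemma}
\label{lem:period}
Let $\gamma$ be an oriented loop in $V$. Suppose that $\iota(\gamma)$ is the oriented boundary of a disk $D\subset M\setminus Z_0$ with symplectic area in $(0,\delta)$, and that $n_i=D\cdot Z_i\in\{0,1\}$ for $1\le i\le6$. Then
\[
\left|\int_\gamma\lambda-\sum_{i=1}^6n_i2^i\right|<\delta.
\]
\end{lemma}

\begin{proof}
The projection of $\iota(\gamma)$ to $\widehat\Sigma$ is contractible. Since $\Sigma\subset\widehat\Sigma$ is $\pi_1$-injective, $\gamma$ is homotopic in $V$ to a loop $\gamma'$ in $\{z_0\}\times F^-$. Let $n_i'$ be the winding number of $\gamma'$ around the $i^{th}$ hole. Let $b_i$ be the area of the component of $S\setminus F^-$ containing $p_i$.

The loop $\gamma'$ bounds a singular disk in $S\setminus\{p_0\}$ with area $\int_{\gamma'}\lambda-\sum_in_i'(2^i-b_i)$. Attaching the homotopy, we get a singular disk $D'$ in $M\setminus Z_0$ with boundary $\iota(\gamma)$, such that
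\[
D'\cdot Z_i=n_i',\qquad\op{area}(D')=\int_\gamma\lambda-\sum_in_i'(2^i-b_i).
\]
The space $M\setminus Z_0$ is an open disk bundle over a surface of positive genus, so it is aspherical. Hence $D$ and $D'$ are homotopic relative to the boundary. Thus $n_i'=n_i$, and
\[
\int_\gamma\lambda-\sum_in_i2^i=\op{area}(D)-\sum_in_ib_i\in(-\delta,\delta).\qedhere
\]
\end{proof}

\section{Properties of the domains $X_w$}
\label{sec:properties}

\begin{theorem}
\label{thm:properties}
Let $w$ be a word of length $\ell$. The domain $X_w$ has the following properties:
\begin{description}
\item{(Tiling)}
The hyperplanes $x=0,1,\ldots,\ell$ cut $X_w$ into integer translates of sets from a fixed finite list. The first and last pieces do not depend on $w$, and the piece in $\{j-1\le x\le j\}$ depends only on $w_j$. Near each of these hyperplanes, $X_w$ agrees with $\R\times[-1,1]\times F$.
\item{(Topology)}
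$X_w$ is simply connected. It has the same volume as $X_{e^\ell}$, and after rounding corners it is diffeomorphic to $X_{e^\ell}$.
\item{(Trivial Words)}
If $w$ is trivial, then $X_w$ is symplectomorphic to $X_{e^\ell}$.
\item{(Nontrivial Words)}
If $w$ is nontrivial, then there is no symplectic embedding $X_w^{\inn}\to X_{e^\ell}^{\out}$.
\end{description}
\end{theorem}

\begin{proof}
The Tiling property and the equality of volumes hold by construction. The group $\pi_1(N_w)$ is normally generated by loops around the holes of the fiber and lifts of loops around the holes of the base. These are the attaching circles of the handles, so $X_w$ is simply connected.

To finish the proof of the Topology property, note that the vertical handles fill in the holes of the fibers over the disk $\{|z-z_0|\le2s\}$. Up to isotopy of the attaching maps, we can replace this disk by the rectangle $Q=[-1,0]\times[-1,1]$. The part of the manifold over $Q$ is then $Q\times D_F$, where $D_F$ is the disk bounded by $\partial_0F$. The word $w$ now enters only through the map $(\bar w,1)\in G$ used to glue the rest of the bundle to the right end of $Q\times D_F$. This map is isotopic to the identity in $D_F$ relative to the boundary. Performing the isotopy along $[-1,0]$ gives the required diffeomorphism.

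\medskip

To prove the Trivial Words property, let $\Sigma'$ be obtained from $\Sigma$ by filling in the two right holes. Let $E\subset\op{int}(\Sigma')$ be a disk in the right part which contains these holes in its interior. The holonomy along $\partial E$ is trivial, so the flat bundle $N_{e^\ell}$ over $\Sigma\setminus E$ extends to a flat bundle over $\Sigma'$, with holonomy group $H$.

Dragging $E$ around a loop $c$ in $\Sigma'\setminus B$ gives a diffeomorphism $\vartheta$ of $\Sigma$ which is the identity on $B$, on $E\cap\Sigma$, and near $\partial\Sigma$. As a diffeomorphism of $\Sigma'$ it is isotopic to the identity relative to $B$. So $\vartheta$ does not change the holonomy of loops in $\Sigma\setminus E$ based at $z_0$. It changes a path from $z_0$ to $E$ by the class of $c$ in $\pi_1(\Sigma')$. Hence it conjugates the holonomies around the two right holes by the holonomy of $c^{\pm1}$.

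Since $w$ is trivial, $(\bar w,1)\in H$. We can therefore choose $c$ so that $\vartheta^*N_{e^\ell}$ and $N_w$ have the same holonomy representation. By Moser's argument we can make $\vartheta$ area-preserving, by an isotopy relative to $B$ and a neighborhood of $\partial\Sigma$. An isomorphism of flat $G$-bundles covering $\vartheta$ is then a symplectomorphism $N_w\to N_{e^\ell}$. Since $G$ acts trivially outside $F^-$, this map is the identity near the attaching regions of the handles. So it extends by the identity over the handles.

\medskip

To prove the Nontrivial Words property, suppose that there is a symplectic embedding $X_w^{\inn}\to X^{\out}_{e^\ell}$. We will show that $w$ is trivial. By Lemma~\ref{lem:handle}, there is a symplectic embedding $\varphi:X_w^{\inn}\to U$ with $\varphi(K_w)\subset V$. Put $M^0=M\setminus(Z_0\cup\cdots\cup Z_6)$ and
\[
j=\iota\circ\varphi:K_w\longrightarrow M^0.
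\]

{\em Step 1: A sphere of small area.}
Choose a compatible almost complex structure $J$ on $M$ which equals $j_*J_0$ on $j(B\times F_1)$, and for which the symplectic surfaces $Z_i$ are holomorphic. We use the following fact \cite{gromov,ruled}. If a closed symplectic four-manifold contains an embedded symplectic sphere of self-intersection zero, then for every compatible $J$, every point lies on a stable $J$-holomorphic curve of genus zero in the class of this sphere.

Apply this to the fiber of $M$ and a point in $j(\{z_0\}\times\op{int}(F^-))$. Since $\pi_2(M)$ is generated by the fiber, the resulting curve is a single somewhere injective sphere $C$, of area $\delta$. It is embedded by the adjunction formula. By positivity of intersections, it meets each $Z_i$ transversely at a single point $x_i$.

{\em Step 2: The sphere contains a copy of the fiber.}
Let $L$ be the component of $j^{-1}(C)\cap\op{int}(B\times F^-)$ through the chosen point. We claim that $|z-z_0|<2n_0r_0$ on $L$. Otherwise $L$ contains points with $|z-z_0|=2r_0,4r_0,\ldots,2n_0r_0$. The open balls of radius $r_0$ about these points are disjoint and lie in $B\times F_1$. The monotonicity inequality then gives $\delta\ge n_0\pi r_0^2>1$, a contradiction.

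It follows that the projection $L\to\op{int}(F^-)$ is proper and holomorphic. It is nonconstant, since $\C^2$ contains no compact complex curve. By \eqref{eqn:delta} its degree is one. So $L$ is the graph of a holomorphic function $z=f(\zeta)$, and
\[
\int|f'|^2\sigma\le\delta-\op{area}(F^-)=\beta.
\]
Let $L^0\subset L$ be the graph over $F^0$, and let $\widehat\gamma_i$ be the graph over $\gamma_i$. By \eqref{eqn:beta}, the integral of $\lambda$ over $\widehat\gamma_i$ is within $1/10$ of $a_i$. The loop $\widehat\gamma_i$ is contractible in $X_w^{\inn}$, which contains $B\times F^-$ and $\{z_0\}\times D^-$. So by Stokes's theorem,
\begin{equation}
\label{eqn:period}
\left|\int_{\varphi(\widehat\gamma_i)}\lambda-a_i\right|<\frac1{10},\qquad i=0,\ldots,6.
\end{equation}

{\em Step 3: The holes match up.}
The simple closed curve $j(\widehat\gamma_i)$ bounds a unique disk $D_i\subset C$ which does not contain $x_0$. Give $D_i$ the complex orientation, so that $\partial D_i=\pm j(\widehat\gamma_i)$. By Lemma~\ref{lem:period} and \eqref{eqn:period}, the integer
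\[
\pm\sum_{x_k\in D_i}2^k
\]
is within $1/5$ of $a_i$, and hence equals $a_i$. So the sign is positive. Moreover $D_0$ contains $x_1,\ldots,x_6$, while for $i\ge1$ the disk $D_i$ contains $x_i$ and no other $x_k$.

The oriented boundary of $L^0$ is $\widehat\gamma_0-\widehat\gamma_1-\cdots-\widehat\gamma_6$. So the seven components of $C\setminus j(L^0)$ are $C\setminus D_0$ and the interiors of $D_1,\ldots,D_6$. Each contains exactly one of the points $x_i$. Consequently
\[
j:L^0\longrightarrow C^0=C\setminus\{x_0,\ldots,x_6\}
\]
is a homotopy equivalence which preserves orientation and takes the $i^{th}$ boundary circle to a loop around $x_i$.

{\em Step 4: Comparing the monodromies.}
Let $\Pi=\pi_1(S\setminus\{p_0,\ldots,p_6\})$, which we identify with $\pi_1(F^-)$ and $\pi_1(F^0)$. This is the fundamental group of the fiber of both $N_w^-$ and $M^0$. It is a normal subgroup of both fundamental groups, because the bases are aspherical.

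The pullback of $M$ to the universal cover of $\widehat\Sigma$ is a trivial flat bundle. Lift $C$ to this cover and project to the fiber, to obtain a map $C\to S$. The preimage of $p_i$ is the single point $x_i$, near which the map is an orientation-preserving diffeomorphism. So we get a proper map $C^0\to S\setminus\{p_0,\ldots,p_6\}$ of degree one. Such a map is surjective on fundamental groups. Both groups are free of rank six, so the surjection is an isomorphism.

The graph $L^0$ is homotopic in $N_w^-$ to $\{z_0\}\times F^0$. Together with Step 3, this shows that $j_*:\pi_1(N_w^-)\to\pi_1(M^0)$ restricts to an automorphism $\alpha$ of $\Pi$ which preserves the conjugacy class of the oriented loop around each $p_i$. By the Dehn-Nielsen-Baer theorem \cite[Thm.\ 8.8]{fm}, the map $\op{PMod}\to\op{Out}(\Pi)$ is injective, and its image consists of the classes of such automorphisms. So $\alpha$ determines an element $[\alpha]\in\op{PMod}$.

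For $c\in\pi_1(N_w^-)$ and $d\in\Pi$ we have
\[
\alpha(cdc^{-1})=j_*(c)\,\alpha(d)\,j_*(c)^{-1}.
\]
The conjugation actions of $\pi_1(N_w^-)$ and $\pi_1(M^0)$ on $\Pi$ induce the holonomy groups $H_w$ and $H$ in $\op{Out}(\Pi)$. Hence $[\alpha]H_w[\alpha]^{-1}\subset H$ in $\op{PMod}$. Applying the homomorphism \eqref{eqn:forget}, we find $g\in G$ with $gH_wg^{-1}\subset H$. By Lemma~\ref{lem:group}, the word $w$ is trivial.
\end{proof}

\begin{remark}
The vertical handles play different roles in the two domains. In the source, they force an embedding to preserve the integrals in \eqref{eqn:period}, and for this their thickness is irrelevant. In the target, Lemma~\ref{lem:handle} shows that they are too thin for the bundle $N_w^-$ to make use of them.
\end{remark}

\section{Application to polyhedra}
\label{sec:polyhedra}

We have not required the smooth objects in \S\ref{sec:definition} to be computable. By the Tiling property, only a finite amount of information about them is needed.

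\begin{lemma}
\label{lem:polyhedra}
There is an algorithm which, given a word $w$, produces simply connected polyhedra $P_w$ and $P_w'$ such that
\[
X_w^{\inn}\subset P_w\subset\op{int}(X_w),\qquad X_w\subset\op{int}(P_w'),\qquad P_w'\subset X_w^{\out}.
\]
\end{lemma}

\begin{proof}
Consider the closed cubes of the grid $\frac1n\Z^4$. Let $A_w(n)$ be the union of the cubes contained in $\op{int}(X_w)$, and let $A_w'(n)$ be the union of the cubes meeting $X_w$. For fixed $n$, the Tiling property shows that both sets can be computed from $w$ using a finite table. Fix $n$ so that the cubes have diameter less than $s$. Then $X_w^{\inn}\subset A_w(n)$ and $A_w'(n)\subset X_w^{\out}$.

Now shrink $\Sigma$, $F$ and the radius of the handles slightly, by amounts independent of $w$, and repeat the construction of $X_w$. This gives a simply connected domain with corners whose interior contains $A_w(n)$, and whose distance from $\R^4\setminus X_w$ has a positive lower bound independent of $w$. So it lies in the interior of $A_w(n')$, for some $n'$ independent of $w$. By rounding corners, taking a fine piecewise linear approximation, and moving the vertices to rational points, we see that there is a simply connected polyhedron $P$ with
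\[
A_w(n)\subset P\subset A_w(n').
\]
These inclusions can be checked by an algorithm. The properties of being a piecewise linear manifold and of being simply connected have finite certificates. So an exhaustive search finds such a polyhedron, which we take as $P_w$.

In the same way, enlarging $\Sigma$, $F$ and the handles, and increasing $n'$ if necessary, we find $P_w'$ with $A_w'(n')\subset P_w'\subset A_w'(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
Let $w$ be a word of length $\ell$. If $w$ is trivial, then $P_w$ embeds into $P'_{e^\ell}$ by the Trivial Words property. Conversely, an embedding of $P_w$ into $P'_{e^\ell}$ restricts to a symplectic embedding $X_w^{\inn}\to X_{e^\ell}^{\out}$, so $w$ is trivial by the Nontrivial Words property. An algorithm for the embedding problem would thus solve the word problem in $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:capacities}.]
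Consider the set of words $w$ such that $c_k(P_w)>c_k(P'_{e^\ell})$ for some $k$, where $\ell$ is the length of $w$. This set is recursively enumerable, and by monotonicity it contains only nontrivial words. The set of all nontrivial words is not recursively enumerable. So there is a nontrivial word $w$ with $c_k(P_w)\le c_k(P'_{e^\ell})$ for all $k$. We take $P=P_w$ and $P'=P'_{e^\ell}$.
\end{proof}

\begin{remark}
The same proof applies to any embedding obstruction whose success can be verified by a finite computation, whether or not it takes the form of a capacity.
\end{remark}

\begin{remark}
The domains $X_w$ have nonzero second homology, so they are not star-shaped. Our argument does not determine whether the embedding problem is decidable for star-shaped or convex polyhedra in $\R^4$. It also does not determine whether the Gromov width, or the capacities defined in \cite{alt}, can be computed for all polyhedra.
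\end{remark}

\begin{thebibliography}{99}

\bibitem{boone} W. W. Boone, {\em The word problem\/}, Ann. of Math. {\bf 70} (1959), 207--265.

\bibitem{chls} K. Cieliebak, H. Hofer, J. Latschev and F. Schlenk, {\em Quantitative symplectic geometry\/}, Dynamics, ergodic theory, and geometry, MSRI Publ. {\bf 54} (2007), 1--44.

\bibitem{cg} D. Cristofaro-Gardiner, {\em Symplectic embeddings from concave toric domains into convex ones\/}, J. Differential Geom. {\bf 112} (2019), 199--232.

\bibitem{fm} B. Farb and D. Margalit, {\em A primer on mapping class groups\/}, Princeton University Press, 2012.

\bibitem{gromov} M. Gromov, {\em Pseudo holomorphic curves in symplectic manifolds\/}, Invent. Math. {\bf 82} (1985), 307--347.

\bibitem{gz} Y. Guggisberg and F. Ziltener, {\em Recognition of objects through symplectic capacities\/}, Differential Geom. Appl. {\bf 84} (2022), 101903.

\bibitem{hk} P. Haim-Kislev, {\em On the symplectic size of convex polytopes\/}, Geom. Funct. Anal. {\bf 29} (2019), 440--463.

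\bibitem{hnn} G. Higman, B. H. Neumann and H. Neumann, {\em Embedding theorems for groups\/}, J. London Math. Soc. {\bf 24} (1949), 247--254.

\bibitem{hl} R. Hind and S. Lisi, {\em Symplectic embeddings of polydisks\/}, Selecta Math. {\bf 21} (2015), 1099--1120.

\bibitem{hls} H. Hofer, V. Lizan and J.-C. Sikorav, {\em On genericity for holomorphic curves in four-dimensional almost-complex manifolds\/}, J. Geom. Anal. {\bf 7} (1997), 149--159.

\bibitem{qech} M. Hutchings, {\em Quantitative embedded contact homology\/}, J. Differential Geom. {\bf 88} (2011), 231--266.

\bibitem{beyond} M. Hutchings, {\em Beyond ECH capacities\/}, Geom. Topol. {\bf 20} (2016), 1085--1126.

\bibitem{alt} M. Hutchings, {\em An elementary alternative to ECH capacities\/}, Proc. Natl. Acad. Sci. USA {\bf 119} (2022).

\bibitem{jz} D. Joksimovi\'c and F. Ziltener, {\em Generating sets and representability for symplectic capacities\/}, arXiv:2003.06442.

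\bibitem{lv} K. Leipold and F. Vallentin, {\em Computing the EHZ capacity is NP-hard\/}, arXiv:2402.09914.

\bibitem{lt} E. Liberman and M. Teicher, {\em The Hurwitz equivalence problem is undecidable\/}, arXiv:math/0511153.

\bibitem{markov} A. A. Markov, {\em The insolubility of the problem of homeomorphy\/}, Dokl. Akad. Nauk SSSR {\bf 121} (1958), 218--220.

\bibitem{ruled} D. McDuff, {\em The structure of rational and ruled symplectic 4-manifolds\/}, J. Amer. Math. Soc. {\bf 3} (1990), 679--712.

\bibitem{mcd} D. McDuff, {\em The Hofer conjecture on embedding symplectic ellipsoids\/}, J. Differential Geom. {\bf 88} (2011), 519--532.

\bibitem{mt} D. McDuff and L. Traynor, {\em The 4-dimensional symplectic camel and related results\/}, Symplectic geometry, London Math. Soc. Lecture Note Ser. {\bf 192} (1993), 169--182.

\bibitem{mclean} M. McLean, {\em Computability and the growth rate of symplectic homology\/}, arXiv:1109.4466.

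\bibitem{mihailova} K. A. Mihailova, {\em The occurrence problem for direct products of groups\/}, Dokl. Akad. Nauk SSSR {\bf 119} (1958), 1103--1105.

\bibitem{novikov} P. S. Novikov, {\em On the algorithmic unsolvability of the word problem in group theory\/}, Trudy Mat. Inst. Steklov. {\bf 44} (1955).

\bibitem{schlenk} F. Schlenk, {\em Symplectic embedding problems, old and new\/}, Bull. Amer. Math. Soc. {\bf 55} (2018), 139--182.

\bibitem{seidel} P. Seidel, {\em A biased view of symplectic cohomology\/}, arXiv:0704.2055.

\end{thebibliography}

\end{document}
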